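\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Boundedness of singularities with a crepant resolution]{On the boundedness of singularities with a crepant resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introques}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
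\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nvol}{\widehat{vol}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ulim}{ulim}

\begin{document}

\begin{abstract}
We prove that isolated $\QQ$-factorial singularities of a fixed dimension, having a projective crepant resolution with at most $N$ exceptional divisors, form a bounded family. The same holds for $\epsilon$-lc singularities and resolutions with relatively nef canonical class. The main step is a lower bound $c^N$ for the normalized volume. Conversely, the normalized volume bounds these singularities up to isomorphism, with no assumption on K-semistability. We also deduce that, in each dimension, the singularities obtained from smooth varieties by a Mori contraction of a divisor to a point are bounded.
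\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two classical finiteness theorems can be phrased in terms of crepant resolutions. First, there are only finitely many Du Val singularities with a given number of exceptional curves. Second, Fano manifolds of a given dimension are bounded~\cite{KMM92}. Hence, so are their anticanonical cones, which have a crepant resolution with a single exceptional divisor. This suggests the following question.

\begin{introques}\label{ques}
Fix the dimension. Is an isolated singularity with a crepant resolution bounded by the number of exceptional divisors?
\end{introques}

For threefolds, the number of compact exceptional divisors is the rank of an associated superconformal field theory, and a classification in rank two is proposed in~\cite{JKKV18}. For toric cones, He, Seong, and Yau conjectured a lower bound for the normalized volume in terms of the topology of a crepant resolution~\cite{HSY18}. In general, there is no torus action, and the exceptional divisors may be non-normal. Small resolutions show that some hypothesis is needed (see Example~\ref{ex:pagoda}). We answer Question~\ref{ques} for $\QQ$-factorial singularities of every dimension. All our resolutions are projective.

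\begin{introthm}\label{introthm:crepant}
Let $d$ and $N$ be positive integers. The isolated $\QQ$-factorial singularities of dimension $d$ that admit a crepant resolution with at most $N$ exceptional divisors form a bounded family.
\end{introthm}

Boundedness is meant up to analytic isomorphism (see Definition~\ref{def:bounded}). In particular, the links of these singularities have finitely many homeomorphism types.

Theorem~\ref{introthm:crepant} is a special case of a more general statement. A birational morphism $\pi\colon Y\to X$ is a \emph{primary blow-up} of $(X;x)$ if it is the normalized blow-up of an $\m_x$-primary ideal. Its \emph{rank} is the number of exceptional divisors. It is \emph{$\epsilon$-Fano} if there is an $\epsilon$-lc pair $(Y,B)$ with $-(K_Y+B)$ nef over $X$.

\begin{introthm}\label{introthm:main}
Let $d$ and $N$ be positive integers and let $\epsilon>0$. The klt singularities of dimension $d$ that admit an $\epsilon$-Fano primary blow-up $Y\to X$ of rank at most $N$, with $Y$ smooth, form a bounded family.
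\end{introthm}

This applies to isolated $\QQ$-factorial $\epsilon$-lc singularities with a \emph{minimal resolution}, i.e., a resolution for which $K_Y$ is nef over $X$. For surfaces, that case follows from the classification of quotient singularities (see, e.g.,~\cite[\S 2]{CZ14}). The theorem also applies to Mori contractions. Mori found the complete list of ways in which a divisor in a smooth threefold is contracted to a point~\cite{Mor82}. We obtain a qualitative version in all dimensions.

\begin{introthm}\label{introthm:mori}
Let $d$ be a positive integer. Consider the $K_Y$-negative extremal contractions $Y\to X$, with $Y$ a smooth projective variety of dimension $d$, that are birational and contract a divisor to a point $x$. The singularities $(X;x)$ form a bounded family.
\end{introthm}

The proof of Theorem~\ref{introthm:main} has two parts. The first is an estimate for the normalized volume, in which $Y$ is allowed to be singular.

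\begin{introthm}\label{introthm:volume}
Let $d$ be a positive integer and let $\epsilon>0$. There is a constant $c=c(d,\epsilon)>0$ with the following property. Let $(X;x)$ be a klt singularity of dimension $d$ and let $\pi\colon Y\to X$ be an $\epsilon$-Fano primary blow-up of rank $N$. Assume that $Y$ is $\QQ$-factorial and that $\nvol(Y;y)\geq\epsilon$ for all closed points $y\in\pi^{-1}(x)$. Then
\[
\nvol(X;x)\geq c^N.
\]
\end{introthm}

To obtain this estimate, we bound the intersection numbers of the exceptional divisors with all extremal curves of $\pi$. This produces an anti-ample exceptional divisor with controlled coefficients, and we count its sections. Related lower bounds for the normalized volume, in terms of a polarization with controlled singularities, appear in the work of Han, Qi, and Zhuang~\cite{HQZ25}. In our setting such a polarization is not given and has to be constructed. The construction relies on the Cartier divisor conjecture of Birkar and Shokurov, proved in the recent preprint~\cite{OAI26} (see Theorem~\ref{thm:cartier}). All of our theorems depend on that result, and the constant $c$ is not effective.

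By a theorem of Xu and Zhuang~\cite{XZ24}, a lower bound for the normalized volume yields boundedness up to special degeneration. The second part of the proof removes the degeneration. We bound the infinitesimal neighbourhoods of the exceptional fibre, and then apply Artin's algebraization theorem and Grauert's formal principle. This also gives the following statement.

\begin{introthm}\label{introthm:converse}
Let $d$ be a positive integer and let $\epsilon>0$. The isolated $\QQ$-factorial klt singularities $(X;x)$ of dimension $d$ that admit a minimal resolution and satisfy $\nvol(X;x)\geq\epsilon$ form a bounded family.
\end{introthm}

Example~\ref{ex:pagoda} shows that Theorem~\ref{introthm:converse} fails if we drop either $\QQ$-factoriality or the existence of a minimal resolution.

We do not settle the broader problem of bounding the normalized volume of a canonical singularity by the Betti numbers of an arbitrary resolution. Remark~\ref{rem:limits} explains where our hypotheses enter.

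\section{Preliminaries}

In this section, we fix our conventions and state the results that we use. We work over $\CC$ and follow~\cite{KM98}. We may and do assume that $d\geq 2$ and $\epsilon\leq 1$.

\subsection{Singularities and primary blow-ups}

A \emph{singularity} $(X;x)$ is a normal affine variety with a closed point. We shrink $X$ around $x$ whenever convenient. Boundaries are effective $\QQ$-divisors. We write $a_{(Y,B)}(v)$ for the log discrepancy of a divisorial valuation $v$, and $a_Y(v)$ if $B=0$. A pair is \emph{$\epsilon$-lc} if all prime divisors over it have log discrepancy at least $\epsilon$.

\begin{definition}\label{def:bounded}
A class of singularities is \emph{bounded} if there is an integer $e$ such that every member satisfies
\[
\widehat{\CO}_{X,x}\simeq \CC[[z_1,\dots,z_e]]/(f_1,\dots,f_s)
\]
for some polynomials $f_i$ of degree at most $e$. Equivalently, the members are formally isomorphic to germs of fibres of a single family of finite type. By Artin approximation, the isomorphisms can be taken to be analytic.
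\end{definition}

\begin{definition}
A projective birational morphism $\pi\colon Y\to X$, with $Y$ normal, is a \emph{primary blow-up} of $(X;x)$ if the following conditions hold:
\begin{enumerate}
\item $\pi$ is an isomorphism over $X\setminus\{x\}$, and
\item there is an effective Cartier divisor $A\neq 0$, supported in $\pi^{-1}(x)$, such that $-A$ is $\pi$-ample.
\end{enumerate}
\end{definition}

This agrees with the definition in the introduction. The fibre $\pi^{-1}(x)$ is connected and of positive dimension, so it is covered by curves. These curves are negative against $A$. Hence, $\pi^{-1}(x)$ equals the support of $A$. We denote its components by $E_1,\dots,E_N$.

\begin{lemma}\label{lem:minimal}
Let $(X;x)$ be an isolated $\QQ$-factorial $\epsilon$-lc singularity that is not smooth. Every minimal resolution $\pi\colon Y\to X$ is an $\epsilon$-Fano primary blow-up, and $a_X(E_i)\leq 1$ for all $i$.
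\end{lemma}

\begin{proof}
Write $K_Y+B=\pi^*K_X$. The negativity lemma~\cite[Lemma 3.39]{KM98} gives $B\geq 0$. Thus, $(Y,B)$ is an $\epsilon$-lc pair and all exceptional divisors have log discrepancy at most $1$. In particular, there is no exceptional divisor over the smooth variety $X\setminus\{x\}$, so $\pi$ is an isomorphism there. Since $X$ is $\QQ$-factorial, there is an effective anti-ample exceptional divisor~\cite[Lemma 2.62]{KM98}.
\end{proof}

\subsection{Normalized volume}

Let $(X;x)$ be a klt singularity of dimension $d$. For a divisorial valuation $v$ centered at $x$, set $\mathfrak a_\lambda(v)=\{f\in\CO_{X,x}\mid v(f)\geq\lambda\}$ and
\[
\vol(v)=\limsup_{\lambda\to\infty}\frac{\ell(\CO_{X,x}/\mathfrak a_\lambda(v))}{\lambda^d/d!}.
\]
The \emph{normalized volume} $\nvol(X;x)$ is the infimum of $a_X(v)^d\vol(v)$ over all such $v$ (see~\cite{Li18,LX20}). It equals $d^d$ at a smooth point. For every $\m_x$-primary ideal $\mathfrak c$, we have
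\begin{equation}\label{eq:liu-lech}
\nvol(X;x)\leq \lct(\mathfrak c)^d\, e(\mathfrak c)\leq d!\,e(\m_x)\,\lct(\mathfrak c)^d\,\ell(\CO_{X,x}/\mathfrak c),
\end{equation}
where $e(\cdot)$ is the Hilbert--Samuel multiplicity. The first inequality is due to Liu~\cite[Theorem 27]{Liu18} and the second to Lech~\cite{Lec60}.

\begin{theorem}[{\cite[Corollary 1.4]{XZ21}}]\label{thm:index}
Let $(X;x)$ be a klt singularity of dimension $d$. The Cartier index at $x$ of any $\QQ$-Cartier Weil divisor is at most $d^d/\nvol(X;x)$.
\end{theorem}

A \emph{special degeneration} of $(X;x)$ is a flat family $\X\to\bA^1$ with a section, such that $\X$ is normal, $K_\X$ is $\QQ$-Cartier, the central fibre $(X_0;x_0)$ is klt, and the family is the product with $(X;x)$ over $\bA^1\setminus\{0\}$. The next statement combines the stable degeneration theorem~\cite{LX18,XZ25} with the boundedness of K-semistable Fano cones~\cite[Theorem 1.1]{XZ24}.

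\begin{theorem}\label{thm:special}
Fix $d$ and $\epsilon$. There is a family of finite type such that every klt singularity $(X;x)$ of dimension $d$ with $\nvol(X;x)\geq\epsilon$ specially degenerates to a member $(X_0;x_0)$ of the family with $\nvol(X_0;x_0)=\nvol(X;x)$.
\end{theorem}

The Hilbert--Samuel function is upper semicontinuous along the section. Hence, the multiplicity and the embedding dimension of $(X;x)$ are bounded in terms of $d$ and $\epsilon$.

\subsection{Contractions of Fano type}

A projective contraction $Y\to X$ is \emph{of Fano type} if $-(K_Y+\Delta)$ is ample over $X$ for some klt pair $(Y,\Delta)$. An $\epsilon$-Fano primary blow-up is of Fano type: take $\Delta=B+\delta A$ with $0<\delta\ll1$.

\begin{theorem}[Uniform Cartier sections~\cite{OAI26}]\label{thm:cartier}
Fix $d$ and $\epsilon$. There is a number $\tau=\tau(d,\epsilon)>0$ with the following property. Let $(Y,B)$ be an $\epsilon$-lc pair of dimension $d$ and let $\pi\colon Y\to X$ be a contraction of Fano type with $\dim X>0$. Assume that $-(K_Y+B)$ is nef over $X$. Then, near any closed point $x\in X$, there is an effective Cartier divisor $D$ passing through $x$ such that $(Y,B+\tau\pi^*D)$ is log canonical over a neighbourhood of $x$.
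\end{theorem}

We take $\tau$ rational and at most $1$. We also need two standard results on a klt pair $(Y,\Delta)$ of dimension $d$ with a projective morphism $Y\to X$.

\begin{theorem}[{\cite{Kaw91}, \cite[Theorem 3.25]{KM98}}]\label{thm:length}
Every $(K_Y+\Delta)$-negative extremal ray of $\overline{NE}(Y/X)$ contains a curve $C$ with $-(K_Y+\Delta)\cdot C\leq 2d$.
\end{theorem}

\begin{theorem}[{\cite{Kol93}, \cite[\S 2.2]{Fuj09}}]\label{thm:free}
There is a positive integer $m=m(d)$ such that, if $L$ is Cartier and both $L$ and $L-(K_Y+\Delta)$ are ample over $X$, then $mL$ is globally generated over $X$.
\end{theorem}

\section{Extremal rays and anti-ample divisors}

In this section, we construct an anti-ample exceptional divisor with controlled coefficients. Throughout, $\pi\colon Y\to X$ is as in Theorem~\ref{introthm:volume}, and $B$ is a boundary showing that $\pi$ is $\epsilon$-Fano. We choose $D$ as in Theorem~\ref{thm:cartier} and write
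\[
\pi^*D=D'+\sum_{i=1}^N h_iE_i,
\]
where $D'$ is the strict transform. Since $D$ is Cartier and passes through $x$, each $h_i$ is a positive integer.

As $\pi$ is of Fano type, the cone $\overline{NE}(Y/X)$ is spanned by finitely many extremal rays, each containing a curve. In each extremal ray $R$, we fix a curve $C_R$ of minimal degree with respect to a $\pi$-ample Cartier divisor. The use of such curves to apply Theorem~\ref{thm:length} to several boundaries at once goes back to Shokurov.

\begin{lemma}\label{lem:rays}
For every extremal ray $R$, we have
\[
\sum_{i=1}^N|E_i\cdot C_R|\leq \frac{8d}{\tau}.
\]
\end{lemma}

\begin{proof}
Let $G$ be the sum of those divisors among $D',h_1E_1,\dots,h_NE_N$ that intersect $C_R$ negatively. Some $E_i$ does, so $G\cdot C_R<0$. Since $0\leq G\leq\pi^*D$, the pair $(Y,B+\frac{\tau}{2}G)$ is klt. Moreover, $R$ is negative for this pair, because $(K_Y+B)\cdot C_R\leq0$. Theorem~\ref{thm:length} and the minimality of $C_R$ give
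\[
-\frac{\tau}{2}\,G\cdot C_R\leq-\Big(K_Y+B+\frac{\tau}{2}G\Big)\cdot C_R\leq 2d.
\]
On the other hand, $\pi^*D\cdot C_R=0$. Therefore,
\[
|D'\cdot C_R|+\sum_{i=1}^N h_i|E_i\cdot C_R|=-2G\cdot C_R\leq\frac{8d}{\tau}.
\]
The lemma follows, as $h_i\geq1$.
\end{proof}

\begin{proposition}\label{prop:ample}
There are a constant $C=C(d,\epsilon)$ and a Cartier divisor $A=\sum a_iE_i$, with $1\leq a_i\leq C^N$, such that $L=\CO_Y(-A)$ and the ideal $I=H^0(Y,L)$ satisfy the following:
\begin{enumerate}
\item $L$ is $\pi$-ample and globally generated,
\item $H^p(Y,L^j)=0$ for all $p>0$ and $j\geq0$, and
\item $H^0(Y,L^j)=I^j$ for all $j\geq0$.
\end{enumerate}
In particular, $Y$ is the blow-up of $I$, and $\m_x^a\subset I$ for $a=\max_i a_i$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:index}, each $rE_i$ is Cartier for $r=\lfloor d^d/\epsilon\rfloor!$. Set $M=8dr/\tau$. By Lemma~\ref{lem:rays}, the vectors
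\[
w_R=(-rE_1\cdot C_R,\dots,-rE_N\cdot C_R)\in\ZZ^N
\]
have $\ell^1$-norm at most $M$. Consider the polyhedron
\[
P=\{u\in\RR^N\mid u_i\geq1\text{ for all $i$, and }\langle w_R,u\rangle\geq1\text{ for all }R\}.
\]
It is non-empty because $\pi$ is a primary blow-up. It contains no line, so it has a vertex $u$. This vertex solves a system $Qu=(1,\dots,1)^t$, where $Q$ is an invertible $N\times N$ matrix whose rows are integral and of $\ell^1$-norm at most $M$. By Cramer's rule, $u'=|\det Q|\,u$ is an integral point of $P$. Up to sign, each coordinate of $u'$ is the determinant of a matrix whose rows have $\ell^1$-norm at most $M+1$. Hence, $u'_i\leq(M+1)^N$.

Set $A_0=r\sum u'_iE_i$. By Kleiman's criterion, $-A_0$ is $\pi$-ample. Then so is $-A_0-(K_Y+B)$, and Theorem~\ref{thm:free} shows that $L_0=\CO_Y(-mA_0)$ is globally generated. Since $\pi$ is birational and $-(K_Y+B)$ is $\pi$-nef, Kawamata--Viehweg vanishing gives $H^p(Y,L_0^j)=0$ for $p>0$ and $j\geq0$. By relative Castelnuovo--Mumford regularity~\cite[Example 1.8.24]{Laz04}, the multiplication map
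\[
H^0(Y,L_0)\otimes H^0(Y,L_0^j)\to H^0(Y,L_0^{j+1})
\]
is surjective for $j\geq d$. Thus, $A=dmA_0$ satisfies (1)--(3), and we may take $C=dmr(M+1)$. The inclusion $\m_x^a\subset I$ holds because $\ord_{E_i}(\m_x)\geq1$ for all $i$.
\end{proof}

\section{A lower bound for the normalized volume}

In this section, we prove Theorem~\ref{introthm:volume}. We keep the notation of the previous section. We begin by comparing log discrepancies on $X$ and on $Y$.

\begin{lemma}\label{lem:compare}
Every divisorial valuation $v$ centered at $x$ satisfies
\[
v(A)\leq\frac{a}{\tau}\,a_X(v)\qquad\text{and}\qquad a_Y(v)\leq\frac{2}{\tau}\,a_X(v).
\]
\end{lemma}

\begin{proof}
The divisor $K_Y+B-\pi^*K_X$ is anti-nef over $X$ and has effective push-forward. By the negativity lemma, it is effective. Together with the choice of $D$, this gives
\[
a_X(v)\geq a_{(Y,B)}(v)\geq\tau\,v(\pi^*D)\geq\tau\sum_i v(E_i).
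\]
The first inequality follows. The second follows from
\[
a_Y(v)=a_X(v)+\sum_i\big(1-a_X(E_i)\big)v(E_i)\leq a_X(v)+\sum_i v(E_i).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:jets}
There is a positive integer $k_0$, depending on $Y$ and $L$, such that
\[
H^0(Y,L^{k+k_0})\to L^{k+k_0}\otimes\CO_{Y,y}/\m_y^k
\]
is surjective for every closed point $y\in Y$ and every $k\geq1$.
\end{lemma}

\begin{proof}
The sections of $L$ define a finite morphism $\phi\colon Y\to X\times\PP^s$ with $\phi^*\CO(1)=L$. Choose $k_0$ so that $\phi_*L^{k_0}$ is globally generated, and let $z=\phi(y)$. The sections of $\CO(k)$ on $X\times\PP^s$ surject onto $\CO(k)\otimes\CO_z/\m_z^k$. Hence, the sections of $\phi_*L^{k+k_0}$ surject onto $\phi_*L^{k+k_0}\otimes\CO_z/\m_z^k$. This module surjects onto $L^{k+k_0}\otimes\CO_{Y,y}/\m_y^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm:volume}]
Let $v$ be a divisorial valuation centered at $x$ and set $\beta=2a_X(v)/\tau$. Choose a closed point $y$ in the center of $v$ on $Y$. For $k\geq1$, consider the ideals
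\[
\mathfrak b_k=\{g\in\CO_{Y,y}\mid v(g)\geq k\beta\}\qquad\text{and}\qquad \mathfrak c_k=\mathfrak b_k+\m_y^k.
\]
By Lemma~\ref{lem:compare}, we have $\lct_y(\mathfrak b_k)\leq a_Y(v)/(k\beta)\leq1/k$. We also have $\lct_y(\m_y^k)\leq d/k$ by~\cite[18.22]{Kol92}. On a klt variety, the threshold of a sum of two ideals is at most the sum of their thresholds, by the summation formula for multiplier ideals~\cite{Tak06}. Thus,
\[
\lct_y(\mathfrak c_k)\leq\frac{d+1}{k}.
\]
By Theorem~\ref{thm:special}, the multiplicity of $Y$ at $y$ is at most a constant $\mu=\mu(d,\epsilon)$. Applying~\eqref{eq:liu-lech} at $y$, we obtain
\begin{equation}\label{eq:colength}
\ell(\CO_{Y,y}/\mathfrak c_k)\geq\frac{\epsilon\,k^d}{d!\,\mu\,(d+1)^d}.
\end{equation}

Let $t$ be a local equation of $A$ at $y$. By Lemma~\ref{lem:jets}, the map
\[
I^{k+k_0}\to\CO_{Y,y}/\mathfrak c_k,\qquad f\mapsto f/t^{k+k_0},
\]
is surjective. It annihilates every $f$ with $v(f)\geq\lambda_k$, where $\lambda_k=(k+k_0)v(A)+k\beta$. Therefore,
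\[
\ell\big(\CO_{X,x}/\mathfrak a_{\lambda_k}(v)\big)\geq\ell(\CO_{Y,y}/\mathfrak c_k).
\]
Letting $k\to\infty$ and using~\eqref{eq:colength}, we get
\[
\vol(v)\geq\frac{\epsilon}{\mu\,(d+1)^d\,(v(A)+\beta)^d}.
\]
By Lemma~\ref{lem:compare}, we have $v(A)+\beta\leq 3a\cdot a_X(v)/\tau$. Since $a\leq C^N$, we conclude that
\[
a_X(v)^d\vol(v)\geq\frac{\epsilon}{\mu}\Big(\frac{\tau}{3(d+1)}\Big)^dC^{-dN}.
\]
As $N\geq1$, the right-hand side is at least $c^N$ for some $c=c(d,\epsilon)>0$.
\end{proof}

\section{Infinitesimal neighbourhoods and algebraization}

In this section, we prove Theorem~\ref{introthm:main}. Fix $d$, $N$, and $\epsilon$, and let $\pi\colon Y\to X$ be as in that theorem. Since $Y$ is smooth, Theorem~\ref{introthm:volume} applies. By Theorem~\ref{thm:special}, the embedding dimension of $(X;x)$ is at most a constant $e=e(d,N,\epsilon)$. Let $A$, $L$, and $I$ be as in Proposition~\ref{prop:ample}. Enlarging $a$, we may assume that it depends only on $d$, $N$, and $\epsilon$. We write $Y_k$ for the subscheme $kA\subset Y$, so that
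\[
Y_k=\Proj\bigoplus_{j\geq0}I^j/I^{j+k}.
\]

\begin{lemma}\label{lem:hilbert}
The vector space $I/I^{k+1}$ embeds $Y_k$ into a projective space, and the homogeneous coordinate ring equals $I^j/I^{j+k}$ in each degree $j\geq1$. For fixed $k$, the dimension of this projective space and the Hilbert polynomial of $Y_k$ belong to finite sets.
\end{lemma}

\begin{proof}
The $\CC$-algebra $\CC\oplus\bigoplus_{j\geq1}I^j/I^{j+k}$ is generated in degree one and its $\Proj$ is $Y_k$. This proves the first claim. By Proposition~\ref{prop:ample}, for $j\geq0$ we have
\[
0\leq\chi(Y_k,L^j)=\ell(I^j/I^{j+k})\leq\ell\big(\CO_{X,x}/\m_x^{a(j+k)}\big)\leq\binom{e+a(j+k)}{e}.
\]
The Hilbert polynomial is determined by its values at $j=0,\dots,d-1$.
\end{proof}

The following lemma is the formal principle of Grauert~\cite{Gra62}, in the form that we need.

\begin{lemma}\label{lem:grauert}
Let $Y\to X$ and $Y'\to X'$ be primary blow-ups of $(X;x)$ and $(X';x')$, with $Y'$ smooth. Let $A$ and $A'$ be effective Cartier divisors whose supports are the exceptional fibres, and set $Y_j=jA$ and $Y'_j=jA'$. Assume that for some $k\geq2$ the following hold:
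\begin{enumerate}
\item there is an isomorphism $Y_k\simeq Y'_k$ that identifies $Y_1$ with $Y'_1$, and
\item $H^1\big(Y'_1,T_{Y'}(-jA')|_{Y'_1}\big)=0$ for all $j\geq k$.
\end{enumerate}
Then $\widehat{\CO}_{X,x}\simeq\widehat{\CO}_{X',x'}$.
\end{lemma}

\begin{proof}
Since $k\geq2$, the isomorphism identifies the conormal bundles of $Y_1$ and $Y'_1$. Suppose that it has been extended to a morphism $\phi_j\colon Y_j\to Y'$ with $j\geq k$. As $Y'$ is smooth, the obstruction to extending $\phi_j$ to $Y_{j+1}$ lies in
\[
H^1\big(Y_1,\phi_j^*T_{Y'}|_{Y_1}\otimes\CO_Y(-jA)\big).
\]
This group vanishes by (2). We obtain compatible morphisms $\phi_j$ for all $j$. They map $Y_1$ into $Y'_1$, and hence $Y_j$ into $Y'_j$. Filter both structure sheaves by the powers of the ideals of $Y_1$ and $Y'_1$. On the graded pieces, $\phi_j$ induces the tensor powers of the isomorphism of conormal bundles. Hence, $\phi_j\colon Y_j\to Y'_j$ is an isomorphism. We conclude by the theorem on formal functions.
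\end{proof}

To construct the bounding family, we take a limit of complete local rings along an ultrafilter, as in~\cite{dFM09,Sch10}. Fix a non-principal ultrafilter on the positive integers. We write $\ulim$ for ultraproducts, and \emph{almost all} refers to this ultrafilter. The field $\KK=\ulim\CC$ is algebraically closed. For a scheme $H$ of finite type over $\CC$, we have $H(\KK)=\ulim H(\CC)$. A point $\ulim h_n$ lies in a constructible subset of $H$ if and only if almost all $h_n$ do.

\begin{proof}[Proof of Theorem~\ref{introthm:main}]
Suppose that the class is not bounded. Choose members $(X_n;x_n)$ such that the $n$-th one has no presentation as in Definition~\ref{def:bounded} with at most $n$ variables and degrees at most $n$. No infinite subsequence is bounded. Let $(R_n,\m_n)$ be the complete local rings, let $I_n\subset R_n$ be the ideals constructed above, and let $Y_{n,k}\subset Y_n$ be the corresponding subschemes.

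\medskip
\noindent\emph{Step 1: The limit ring.}
Each $R_n$ is a quotient of $\CC[[z_1,\dots,z_e]]$. Therefore,
\[
R=\varprojlim_k\ \ulim R_n/\m_n^k
\]
is a quotient of $\KK[[z_1,\dots,z_e]]$, and its maximal ideal $\m$ satisfies $R/\m^k=\ulim R_n/\m_n^k$. Let $J\subset R$ be the preimage of $\ulim I_n/\m_n^a$. In algebras of bounded dimension, products of subspaces commute with ultraproducts. Since $\m_n^a\subset I_n$, it follows that
\begin{equation}\label{eq:pieces}
J^j/J^{j+k}=\ulim I_n^j/I_n^{j+k}\qquad\text{for all $j$ and $k$.}
\end{equation}
Let $Z\to\Spec R$ be the blow-up of $J$ and let $Z_k\subset Z$ be the subscheme defined by $J^k\CO_Z$.

Fix $k$ and choose bases of the spaces $I_n/I_n^{k+1}$. By Lemma~\ref{lem:hilbert}, almost all pairs $Y_{n,1}\subset Y_{n,k}$ define points of a single product $H_k$ of two Hilbert schemes. These points determine a $\KK$-point of $H_k$. A point of a Hilbert scheme is determined by the graded pieces of large degree of the homogeneous coordinate ring. By~\eqref{eq:pieces}, our $\KK$-point is thus the pair $Z_1\subset Z_k$.

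\medskip
\noindent\emph{Step 2: The scheme $Z$ is regular and integral.}
At a closed point $y\in Y_{n,k}$, the ideal of $Y_{n,k}$ in the smooth variety $Y_n$ is contained in $\m_y^k$. Hence,
\[
\ell(\CO_{Y_{n,k},y}/\m_y^k)=\binom{d+k-1}{d}.
\]
The condition that this equality holds at every closed point is constructible on $H_k$. So it holds for $Z_k$, for every $k$. At a closed point $z\in Z_1$, we have $\CO_{Z,z}/\m_z^k=\CO_{Z_k,z}/\m_z^k$. Thus, $\CO_{Z,z}$ has the Hilbert--Samuel function of a regular local ring of dimension $d$, and so it is regular of dimension $d$. Since $Z$ is proper over $R$, every point of $Z$ specializes to a closed point of $Z_1$. Hence, $Z$ is regular. Geometric connectedness is also constructible, so $Z_1$ is connected. It follows that $Z$ is integral.

\medskip
\noindent\emph{Step 3: Algebraization.}
The ring $R'=H^0(Z,\CO_Z)$ is a normal domain that is finite over $R$. Hence, it is a complete local ring with residue field $\KK$. Its punctured spectrum is isomorphic to $Z\setminus Z_1$, which is regular. For $j\gg0$, the map $J^j\to H^0(Z,J^j\CO_Z)$ is an isomorphism, and it factors through the submodule $J^jR'$. Therefore, $Z$ is also the blow-up of $JR'$.

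By Artin's theorem~\cite[Theorem 3.8]{Art69}, a complete normal local $\KK$-algebra with residue field $\KK$ and an isolated singularity is algebraizable. That is, $R'\simeq\widehat{\CO}_{X',x'}$ for a normal affine $\KK$-variety $X'$ and a closed point $x'$. The ideal $JR'$ comes from an $\m_{x'}$-primary ideal. Let $Y'\to X'$ be its blow-up, let $A'$ be the exceptional Cartier divisor, and set $Y'_k=kA'$. Then $Y'\times_{X'}\Spec R'=Z$. Thus, we have compatible isomorphisms $Y'_k\simeq Z_k$ for all $k$. After shrinking $X'$, the variety $Y'$ is smooth.

\medskip
\noindent\emph{Step 4: Spreading out.}
The data $(X',x',Y',A')$ are defined over a finitely generated $\CC$-subalgebra $\Lambda\subset\KK$. We obtain a family $\Y'\to\X'\to S=\Spec\Lambda$ with a section of $\X'\to S$. After shrinking $S$, we may assume the following: $\Y'$ is smooth over $S$, the fibres of $\X'$ are normal, each $\Y'_s\to\X'_s$ is a primary blow-up, and $A'$ extends to a relative effective Cartier divisor $\mathcal A'$ that is projective over $S$ and anti-ample over $\X'$. By relative Serre vanishing and base change, there is $k\geq2$ such that
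\[
H^1\big(\mathcal A'_s,T_{\Y'_s}(-j\mathcal A'_s)|_{\mathcal A'_s}\big)=0\qquad\text{for all $s\in S$ and $j\geq k$.}
\]

Fix this $k$. Enlarge $\Lambda$ so that the point $[Z_1\subset Z_k]$ of $H_k$, and the isomorphism of this pair with $Y'_1\subset Y'_k$, are defined over $\Lambda$. The inclusion $\Lambda\subset\KK$ is a point $\ulim s_n$ of $S(\KK)$. For almost all $n$, the image of $s_n$ in $H_k$ is $[Y_{n,1}\subset Y_{n,k}]$. For these $n$, the pair $Y_{n,1}\subset Y_{n,k}$ is isomorphic to $\mathcal A'_{s_n}\subset k\mathcal A'_{s_n}$. By Lemma~\ref{lem:grauert}, the ring $R_n$ is isomorphic to the complete local ring of $\X'_{s_n}$ at the marked point. Hence, an infinite subsequence of the $(X_n;x_n)$ is bounded. This is a contradiction.
\end{proof}

\section{Boundedness for minimal resolutions and Mori contractions}

In this section, we deduce the remaining theorems and give examples concerning their hypotheses.

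\begin{proof}[Proof of Theorem~\ref{introthm:crepant}]
A singularity with a crepant resolution is canonical, and a crepant resolution is minimal. The statement follows from Lemma~\ref{lem:minimal} and Theorem~\ref{introthm:main} with $\epsilon=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm:mori}]
The variety $X$ is $\QQ$-factorial and terminal. The exceptional locus is a prime divisor $E$, and both $-E$ and $-K_Y$ are ample over $X$. Thus, Theorem~\ref{introthm:main} applies with $B=0$ and $N=\epsilon=1$.
\end{proof}

For Theorem~\ref{introthm:converse}, we need to control the rank by the normalized volume.

\begin{lemma}\label{lem:rank}
Let $(X;x)$ be a klt singularity of dimension $d$ with $\nvol(X;x)\geq\epsilon$. The number of prime divisors over $X$ with center $x$ and log discrepancy at most $1$ is bounded in terms of $d$ and $\epsilon$.
\end{lemma}

\begin{proof}
Let $\X\to\bA^1$ be the special degeneration of Theorem~\ref{thm:special}. Let $N$ and $N_0$ be the numbers of such divisors for $(X;x)$ and $(X_0;x_0)$. They are finite by~\cite[Proposition 2.36]{KM98}.

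First, we bound $N_0$. Since $X_0$ lies in a fixed family, it has a log resolution $V\to X_0$ whose exceptional divisor $G=\sum G_j$ contains the fibre over $x_0$ and has a bounded number of strata. By Theorem~\ref{thm:index}, we have $a_{X_0}(G_j)\geq\epsilon/d^d$ after shrinking $X_0$. For a prime divisor $F$ with center $x_0$, we have
\[
a_{X_0}(F)=a_{(V,G)}(F)+\sum_j a_{X_0}(G_j)\ord_F(G_j).
\]
The first term is a non-negative integer and the sum is positive. If $a_{X_0}(F)\leq1$, then the first term vanishes. So $F$ is monomial at a stratum of $G$, with weights at most $d^d/\epsilon$. This bounds $N_0$.

Now, we show that $N\leq N_0$. By inversion of adjunction, $(\X,X_0)$ is plt. The $N$ divisors over $X$ induce divisors $\E_1,\dots,\E_N$ over $\X$, whose center is the section and whose log discrepancies are at most $1$. By~\cite[Corollary 1.4.3]{BCHM10}, there is a projective birational morphism $g\colon\W\to\X$, with $\W$ $\QQ$-factorial, that extracts exactly these divisors. The fibre $W_0=g^*X_0$ is the strict transform of $X_0$, and
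\[
K_\W+W_0+\Gamma=g^*(K_\X+X_0)\qquad\text{with }\Gamma\geq0.
\]
Hence, $W_0$ is normal. By adjunction, every exceptional divisor of $W_0\to X_0$ has log discrepancy at most $1$. The restrictions $\E_i|_{W_0}$ are supported over $x_0$, so they lie in a $\QQ$-vector space of dimension at most $N_0$.

If $N>N_0$, then a non-zero combination $\E=\sum c_i\E_i$ restricts to zero on $W_0$. The preimage of the section is projective over $\bA^1$. Applying~\cite[Proposition 1.4.14]{Laz04} to $\pm\E$ on this preimage, we see that $\E|_{W_t}$ is numerically trivial over $X$ for very general $t$. But $\E|_{W_t}$ is a non-zero exceptional divisor, which contradicts the negativity lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm:converse}]
We may assume that $(X;x)$ is not smooth. By Theorem~\ref{thm:index}, it is $\epsilon'$-lc for $\epsilon'=\epsilon/d^d$. By Lemma~\ref{lem:minimal}, a minimal resolution is an $\epsilon'$-Fano primary blow-up. Its rank is bounded by Lemma~\ref{lem:rank}. We conclude by Theorem~\ref{introthm:main}.
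\end{proof}

\begin{example}\label{ex:pagoda}
For $k\geq2$, consider the isolated threefold singularity
\[
X_k=\{xy=z^2-w^k\}\subset\bA^4.
\]
Its Tjurina number is $k-1$, so no infinite set of these singularities is bounded. They all degenerate to $\{xy=z^2\}$, and their normalized volumes are bounded away from zero (see~\cite{LMS22}).

If $k$ is even, then blowing up $(x,z-w^{k/2})$ gives a crepant resolution without exceptional divisors. Hence, $\QQ$-factoriality cannot be omitted from Theorems~\ref{introthm:crepant} and~\ref{introthm:converse}. If $k$ is odd, then $X_k$ is factorial. Hence, the existence of a minimal resolution cannot be omitted from Theorem~\ref{introthm:converse}.
\end{example}

\begin{example}
For $r\geq2$, the minimal resolution of the surface singularity $\frac1r(1,1)$ is a primary blow-up of rank one, and the singularity has multiplicity $r$. Thus, $\epsilon$ has to be fixed in Theorem~\ref{introthm:main}. The Du Val singularity $A_N$ has normalized volume $4/(N+1)$, so the bound in Theorem~\ref{introthm:volume} has to depend on $N$. We do not know the optimal dependence.
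\end{example}

\begin{remark}\label{rem:limits}
Both hypotheses on $\pi$ enter in the construction of $A$. The nefness of $-(K_Y+B)$ allows us to apply the length bound to every extremal ray in Lemma~\ref{lem:rays}. The existence of some anti-ample exceptional divisor makes the polyhedron in Proposition~\ref{prop:ample} non-empty. For this reason, our argument gives no estimate for small resolutions, nor for resolutions that are not of Fano type.
\end{remark}

\end{document}
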